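\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Proof}{\noindent{\bf Proof.} }
\newcommand{\Endproof}{\hfill$\square$\medskip}

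\title{Heegner points and the undecidability of maximal abelian
extensions of totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k$ be any totally real number field. We show that $\ZZ$ is
first-order definable in the maximal abelian extension of $k$, which
therefore has an undecidable theory. The same holds for the maximal
unramified extension of $k$, and for all finite extensions of these
fields. The proof replaces norm equations by $2$-coverings of elliptic
curves, on which rational points are supplied by Heegner points.
\end{abstract}

\section{Introduction}

An algebraic extension $L$ of $\QQ$ is usually proved undecidable in two
steps: one defines the ring of integers $\OO_L$ in $L$, and then $\ZZ$ in
$\OO_L$. J.~Robinson \cite{Rob59} did this for number fields. The first
step was carried over to many infinite extensions by C.~Videla
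\cite{Videla} and A.~Shlapentokh \cite{Shl}. B.~Mazur, K.~Rubin and
Shlapentokh \cite{MRS} completed both steps for every Galois extension of a
number field whose degree is not divisible by all integers. For larger
fields there has been recent progress on the second step: C.~Springer
\cite{Springer} defined $\ZZ$ in the ring of all cyclotomic integers, and
\cite{MRS2} treats the integers of every abelian extension of $\QQ$.

Such results do not pass automatically to the fields. The ring of all
totally real integers is undecidable \cite{Rob62}, but its field of
fractions is decidable \cite{FHV}. Moreover, the definitions of $\OO_L$
quoted above rest on local obstructions to norm equations. These
obstructions disappear over the maximal abelian extension $k^{\ab}$ of a
number field $k$, whose local degrees are divisible by every integer.

In this paper we carry out both steps for $k^{\ab}$, where $k$ is an
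arbitrary totally real number field. In fact we need no condition of
commutativity or solubility on the global Galois group. Call $L$
{\em locally almost abelian} if for every prime $p$ there is a finite
extension $k_p/\QQ_p$ such that each embedding $L\to\bar\QQ_p$ has image in
$k_p^{\ab}$. Our main result is

\begin{theorem}\label{main}
Let $L$ be a Galois extension of a number field. Suppose that $L$ is locally
almost abelian and has finite degree over a totally real field. Then $\OO_L$
and $\ZZ$ are definable in $L$, in the language of rings and without
parameters. In particular, the first-order theory of $L$ is undecidable.
\end{theorem}

The hypotheses are preserved by finite extensions and finite composita. They
hold for
\begin{itemize}
\item every abelian extension of a totally real number field $k$, including
$k^{\ab}$ (the complex conjugations generate a finite subgroup of
$\Gal(k^{\ab}/k)$);
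\item the maximal extension of such a field $k$ unramified at all finite and
infinite places;
\item the maximal cyclotomic extension of an arbitrary number field.
\end{itemize}

\noindent{\bf Remark.} The local hypothesis cannot be dropped, by
\cite{FHV}. The totally real subfield is used to construct Heegner points,
and again in Lemma \ref{real}. We prove nothing about $k^{\ab}$ when $k$ has
a complex place, nor do we settle the existential theory of $L$.
\medskip

The idea is to fix a $2$-descent class on an elliptic curve, and to consider
the quadratic twists on which it comes from a rational point. A local
obstruction at $p$, which survives over $L$, confines these twists to one
$p$-adic square class. Heegner points show that there are many of them over
each totally real number field in $L$. An additive argument then produces
from them a $p$-adic ball, by a formula independent of $p$ and of the number
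field.

We use V.~Kolyvagin's exchange of primes \cite{Kol}, and the control of
Selmer groups by twisting due to Mazur and Rubin \cite{MR}. Over $\QQ$,
non-vanishing is transferred between quadratic twists by $2$-adic
congruences in recent work on the $2$-converse theorem \cite{BT,OpenAI}, and
Z.~Sun \cite{Sun} relates Kolyvagin classes to a simultaneous descent on two
twists. These are the closest relatives of \S\S\ref{SectSelmer}--\ref{SectDerived},
although we do not use their results. The congruences in \S\ref{SectTwists}
are of the kind used by D.~Kriz with C.~Li \cite{KL} and with
A.~Nordentoft \cite{KN}.

We begin in \S\ref{SectLocal} with the local obstruction, and recall what we
need about Heegner points in \S\ref{SectHeegner}. We construct a family of
twists with small Selmer groups in \S\ref{SectSelmer}, and find a non-trivial
Heegner point on one of them in \S\ref{SectDerived}. From this one twist we
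obtain many in \S\ref{SectTwists}, and an open set in \S\ref{SectOpen}.
Integrality at a prime is defined in \S\ref{SectPrime}, and Theorem
\ref{main} is proved in \S\ref{SectProof}.

\section{The local obstruction}\label{SectLocal}

Let $L^+$ be the maximal totally real subfield of $L$. For a finite place $v$
of $L$, let $L_v$ be the union of the completions at $v$ of the number fields
in $L$. By Hensel's lemma, $1+t$ is a square in $L_v$ if $v(t)>v(4)$.

\begin{proposition}\label{parameters}
Let $L$ be as in Theorem \ref{main}.
\begin{enumerate}
\item $L^+$ is Galois over a number field. For every odd prime $p$, it
contains a number field over which all its ramification indices above $p$
are odd.
\item After replacing $L$ by its compositum with a finite Galois extension of
$\QQ$, we have $\zeta_8\in L$, and for every prime $p$ there are non-zero
algebraic integers $\pi,\varpi\in L^+$ such that
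\[
\pi\notin L_v^{\times2}\quad\mbox{and}\quad v(\varpi)\notin 6\,v(L^\times)
\qquad\mbox{for all } v\mid p.
\]
\end{enumerate}
\end{proposition}

\Proof If $L/k$ is Galois, then so is $L^+/(L^+\cap k)$. The value group of
$k_p^{\ab}$ has the form $e^{-1}\ZZ[1/p]$. Hence for odd $p$ the power of $2$
in the ramification indices above $p$ is bounded. It is attained, at all
places above $p$, in some finite Galois subextension. This proves (1).

For (2), we may assume that $L=L^+k_0$, where $k_0/\QQ$ is finite Galois and
contains $\zeta_8$. If $p$ is unramified in $k_0$, then $p$ is odd and $L/L^+$
is unramified above $p$. We take $\pi=\varpi$ to be a uniformizer at all
places above $p$ of the number field in (1).

For the finitely many other $p$, we may assume that $k_p/\QQ_p$ is Galois. The
value group of $k_p^{\ab}$ is not $6$-divisible. Also $k_p^{\ab}$ contains a
non-square: for odd $p$ this is seen from the value group, and for $p=2$ it
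holds because the maximal pro-$2$ extension of $k_p$ is not abelian. Choose
$k_p'\subset k_p^{\ab}$, finite and Galois over $\QQ_p$, containing elements
which witness both facts. By weak approximation and Krasner's lemma there is a
totally real finite Galois extension $k_1/\QQ$ whose completions at these
primes are the $k_p'$. All embeddings of $Lk_1$ in $\bar\QQ_p$ still land in
$k_p^{\ab}$, so weak approximation gives $\pi,\varpi\in k_1$ as required for
$Lk_1$. As $Lk_1=(Lk_1)^+k_0$, the previous paragraph applies to $Lk_1$ at the
remaining primes. \Endproof

If $k'/\QQ$ is the Galois extension generated by a root of an irreducible
polynomial $f$, then $Lk'\cong L[x]/(f_1)$ for {\em every} irreducible factor
$f_1$ of $f$ over $L$. So parameter-free definitions in $Lk'$ yield such
definitions in $L$. We assume from now on that $L$ satisfies (2).

Until \S\ref{SectProof} we fix $p,\pi,\varpi$ and an odd prime $p'\ne p$.
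Choose a number field $F_0\subset L^+$ containing $\pi$ and $\varpi$, such that
$L^+/F_0$ is Galois with odd ramification indices above $p'$. Hilbert's
irreducibility theorem, with weak approximation, provides a monic cubic
$g\in F_0[x]$ such that $g$ and $E:y^2=g(x)$ satisfy the following.
\begin{itemize}
\item[(a)] The discriminant $\Delta$ of $g$ is totally negative.
\item[(b)] At every $v\mid p'$, $E$ has multiplicative reduction and
$\mathrm{ord}_v\,j(E)=-1$.
\item[(c)] At every $v\mid p$, $g$ has roots $e_1,e_2,e_3\in F_{0,v}$ with
$v(e_1-e_2)>v(16(e_2-e_3))$.
\item[(d)] The Galois images on $V:=E[2]$ and on $E[3]$ are $S_3$ and
$\mathrm{GL}_2(\FF_3)$.
\end{itemize}
Both groups in (d) are generated by complex conjugations. Hence (d) persists
over every totally real number field $F\supset F_0$, and $E$ is modular over
$F$ by \cite[Theorem 3]{FLS}.

Let $\theta$ be the class of $x$ in $L[\theta]=L[x]/(g)$. For a field
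$F\supset F_0$ we identify $H^1(F,V)$ with the classes of square norm in
$F[\theta]^\times/F[\theta]^{\times2}$. The twist $E^d:dy^2=g(x)$ has
$2$-torsion $V$, and its Kummer map sends a point $(x,y)$ with $y\neq0$ to
$d(x-\theta)$. For $\gamma\in L[\theta]$ put
\[
T(\gamma)=\{d\in L^\times \mid d(x-\theta)=\gamma\xi^2
\mbox{ for some } x\in L,\ \xi\in L[\theta]^\times\},
\]
and let $T_4(\gamma)$ be the set of products of four elements of $T(\gamma)$.
Both sets are stable under $L^{\times2}$. Call $\gamma$ {\em admissible} if it
is invertible and $\gamma(e_1)/\gamma(e_2)\notin L_v^{\times2}$ for all
$v\mid p$.

\begin{lemma}\label{obstruction}
Let $v\mid p$, and let $\gamma\in L_v[\theta]^\times$ with
$\gamma(e_1)/\gamma(e_2)\notin L_v^{\times2}$. If $d,x\in L_v$ and
$d(x-\theta)\in\gamma L_v[\theta]^{\times2}$, then
$d\in\gamma(e_3)(e_2-e_3)L_v^{\times2}$. In particular, if $\gamma$ is
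admissible, then $T_4(\gamma)\subset L_v^{\times2}$ for all $v\mid p$.
\end{lemma}

\Proof The element $(x-e_1)/(x-e_2)=1+(e_2-e_1)/(x-e_2)$ is not a square. So
\[
v(x-e_2)\ge v(e_1-e_2)-v(4)>v(4(e_2-e_3)),
\]
and $(x-e_3)/(e_2-e_3)$ is a square. Now evaluate at $\theta=e_3$. \Endproof

For each place $v\mid p$ of $F_0$, define $x_v\in F_{0,v}$ by
$(x_v-e_1)/(x_v-e_2)=\pi$. By (c) we have $x_v\ne e_3$, so $d_v:=g(x_v)\ne0$.
Let $c_v\in H^1(F_{0,v},V)$ be the Kummer class of $(x_v,1)\in E^{d_v}$. A class
in $H^1(F_0,V)$ is {\em standard} if it localizes to $c_v$ at all $v\mid p$.
We use the same word for its restrictions to larger fields, and for its
representatives $\gamma\in F_0[\theta]$. These representatives are admissible.

\section{Heegner points and Kolyvagin primes}\label{SectHeegner}

In \S\S\ref{SectHeegner}--\ref{SectOpen} we fix a finite Galois extension
$F/F_0$ inside $L^+$.

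Prescribe the square class of $d\in F^\times$ at finitely many places,
including the archimedean, dyadic and bad ones. This fixes the root number of
$E^d$. By \cite[Theorem B]{FH}, infinitely many such twists have analytic rank
$0$ if the root number is $1$, and analytic rank $1$ if it is $-1$. An
unramified twist at one place above $p'$ changes the root number. So we can
choose $d_0,D\in F^\times$ such that
\begin{itemize}
\item $d_0/d_v$ and $D/\pi$ are squares at all places above each $v\mid p$;
\item $F(\sqrt{d_0},\sqrt D)/F$ is unramified above $p'$;
\item $D$ is totally negative and is not a square in
$F(\sqrt\pi,\sqrt\Delta)$;
\item $A:=E^{d_0}$ and $A^D$ have analytic ranks $1$ and $0$ over $F$.
\end{itemize}
Since these curves have a place of multiplicative reduction, they have ranks
$1$ and $0$ and finite Tate--Shafarevich groups (\cite[Theorem A]{Zhang}; see
also \cite[Theorem 3.2]{Nek}). By the Cassels pairing,
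\begin{equation}\label{parity}
\dim\Sel_2(A/F)\mbox{ is odd},\qquad \dim\Sel_2(A^D/F)\mbox{ is even}.
\end{equation}
Put $K=F(\sqrt D)$. As $\Gal(K(V)/K)=S_3$, no twist of $A$ has a point of
order $2$ over an abelian extension of $K$.

For a prime $\fl$ of good reduction, write $|\fl|$ for its norm, $\Fr_\fl$ for
the Frobenius endomorphism of $A$ modulo $\fl$, and $a_\fl$ for its trace. The
theory of CM points on Shimura curves gives a finite set $S$ of places of $F$
with the following property. For each square-free product $n$ of primes outside
$S$ which are inert in $K$, there are a finite abelian extension $H(n)/K$ and a
point $x_n\in A(H(n))$ such that:
\begin{itemize}
\item[(H1)] $H(n)/K$ is unramified outside $S$ and $n$, and $H(n\fl)/H(n)$ has
degree $|\fl|+1$ and is totally ramified above $\fl$. The field $H(n)$ contains
each abelian extension of $K$ which is split above $S$, tame above $n$ and
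unramified elsewhere, and whose Artin map kills the ideles of $F$.
\item[(H2)] $\Tr_{H(n\fl)/H(n)}\,x_{n\fl}=a_\fl x_n$.
\item[(H3)] $x_{n\fl}\equiv\Fr_\fl(x_n)$ modulo every prime above $\fl$.
\item[(H4)] $\Tr_{H(1)/K}\,x_1$ has infinite order.
\end{itemize}
Indeed, $L(A/K,s)$ has a simple zero at $s=1$, so
\cite[Theorems 1.2 and 1.3]{YZZ} give a Shimura curve, a parametrization of $A$
and a CM point satisfying (H4). The points $x_n$ and the relations (H1)--(H3)
are those of \cite[\S\S2 and 4]{Nek}. We take the level small enough that the
unit index occurring there is $1$.

Enlarge $S$ so that it is stable under $\Gal(F/F_0)$ and contains the places
above $2pp'\infty$, those ramified over $\QQ$, those where $E$ has bad
reduction, and those where $d_0$ or $D$ is not a unit. We also require the
$S$-class groups of $F$ and $K$ to be trivial.

Now let $M\ge2$ be an integer, to be chosen in \S\ref{SectDerived}. Nothing so
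far depends on it. Let $\Omega_2$ be the Galois closure over $F_0$ of
$K(\mu_{2^{M+1}},(\OO_{K,S}^\times)^{1/2^M})$. This is a $2$-extension of $F$.
Put $\Omega=\Omega_2(E[2^{M+1}])$. Let $F_1$ be $F_0$ or $F$. A
{\em Kolyvagin prime} of $F_1$ is a prime, not in or below $S$, whose Frobenius
in $\Gal(\Omega/F_1)$ is a complex conjugation. A Kolyvagin prime of $F_0$
splits completely into Kolyvagin primes of $F$. A Kolyvagin prime $\fl$ of $F$
is inert in $K$, and
\[
|\fl|+1\equiv a_\fl\equiv0 \pmod{2^{M+1}}.
\]

By (a), the Frobenius of a Kolyvagin prime $\fl$ acts on $V$ as a
transposition. So $H^1(F_{1,\fl},V)$ is a plane over $\FF_2$, and its
unramified subgroup $U_\fl$ is a line, which we identify with $\FF_2$.

\begin{lemma}\label{cheb}
Let $W\subset H^1(F_1,V)$ be a finite group of classes unramified above $p'$,
and let $\lambda:W\to\FF_2$ be linear. Then there are infinitely many Kolyvagin
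primes $\fl$ of $F_1$ with $u_\fl=\lambda(u)$ for all $u\in W$.
\end{lemma}

\Proof We first show that a non-zero $u\in W$ stays non-zero over $\Omega$. It
is non-zero over $F$, as $V$ has no invariants there. Since $H^1(S_3,V)=0$ and
$V$ is simple, it defines a surjection $\rho:G_F\to V\rtimes S_3=S_4$. Suppose
that $\rho$ factors through $\Gal(\Omega/F)$. The normal subgroup
$\Gal(\Omega/F(E[2^{M+1}]))$ embeds in the $2$-group $\Gal(\Omega_2/F)$, so it
commutes with all elements of odd order. Its image in $S_4$ is therefore
trivial. Thus $\rho$ factors through the image of $G_F$ in
$\mathrm{GL}(T_2E)$.

By (b) and the choice of $F_0$, inertia at a place above $p'$ acts on $T_2E$
through a transvection which is non-trivial modulo $2$. As $u$ is unramified
there, $\rho$ maps it to a transposition. Two conjugates of this transvection
with distinct fixed lines modulo $2$ generate $\mathrm{SL}(T_2E)$
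topologically. So two transpositions generate a normal subgroup of $S_4$, which
is absurd.

Since $V$ is absolutely simple, it follows that evaluation
$G_\Omega\to\mathrm{Hom}(W,V)$ is surjective. Let $\tau$ be a complex
conjugation and $\sigma\in G_\Omega$. At a prime with Frobenius $\tau\sigma$,
the localization of $u$ is $u(\tau)+u(\sigma)\in V/(\tau-1)V$. Choose $\sigma$
suitably and apply the Chebotarev density theorem. \Endproof

Let $\fl$ be a Kolyvagin prime of $F$. The $S$-units of $K$ and the elements of
$(\OO_F/\fl)^\times$ are $2^M$th powers in $(\OO_K/\fl)^\times$. By class field
theory, the maximal abelian extension $K(\fl)/K$ of exponent $2^M$ which is
split above $S$ and unramified outside $\fl$ is cyclic of degree $2^M$. It is
totally ramified at $\fl$, and its Artin map kills the ideles of $F$. Hence it
lies in $H(\fl)$, it is dihedral over $F$, and all other inert primes split
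completely in it.

There is a real place at which an $S$-unit of $F$ is positive if and only if it
is a square modulo $\fl$. So there is $s_\fl\in F^\times$ which is a square at
the finite places of $S$, and such that $\fl$ is the only prime ramified in
$F(\sqrt{s_\fl})$. We have $K(\sqrt{s_\fl})\subset K(\fl)$.

In the next two sections $b,m,n$ denote square-free products of Kolyvagin primes
of $F$, and $\nu(n)$ is the number of primes in $n$. We put
$s_n=\prod_{\fl\mid n}s_\fl$, and let $K(n)$ be the compositum over $K$ of the
$K(\fl)$ for $\fl\mid n$. Then
$\Gal(K(n)/K)=\prod_{\fl\mid n}\Gal(K(\fl)/K)$.

\section{Selmer groups}\label{SectSelmer}

Put $\Sel^+(m)=\Sel_2(A^{s_m}/F)$ and $\Sel^-(m)=\Sel_2(A^{Ds_m}/F)$. Both lie
in $H^1(F,V)$. Call $m$ {\em minimal} if $\Sel^-(m)=0$ and $\Sel^+(m)$ is
generated by a standard class.

\begin{proposition}\label{cube}
For every $t\ge1$ there is a constant $C$, independent of $M$, with the
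following property. There are pairwise coprime $b_1,\ldots,b_t$ with
$\nu(b_1\cdots b_t)\le C$, such that $\prod_{i\in I}b_i$ is minimal for every
non-empty $I\subset\{1,\ldots,t\}$.
\end{proposition}

We will use the following facts, over $F_0$ and over $F$; see \cite[\S4]{PR}
and \cite[\S\S2, 3 and 5]{KMR}. For a finite set $\Sigma$ of places, write
$\cH_\Sigma=\bigoplus_{v\in\Sigma}H^1(F_{1,v},V)$.
\begin{itemize}
\item[(Q1)] Each local group $H^1(F_{1,v},V)$ carries a quadratic form $q_v$
whose bilinear form is the Tate pairing. The Kummer image of every twist of $E$
is Lagrangian, and $\sum_vq_v$ vanishes on global classes.
\item[(Q2)] Impose Lagrangian conditions, almost all unramified, outside
$\Sigma$. The global classes satisfying them map onto a Lagrangian of
$\cH_\Sigma$.
\item[(Q3)] Lagrangians fall into two families, $\Lambda$ and $\Lambda'$ being
in the same one when $\dim\Lambda/(\Lambda\cap\Lambda')$ is even. Replacing the
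local condition $\Lambda$ by $\Lambda'$ changes the dimension of the Selmer
group by this number, modulo $2$.
\end{itemize}
The local groups vanish at real places, by (a). Above $p'$ the component groups
have odd order, so the Kummer image of an unramified twist is the unramified
subgroup. At a Kolyvagin prime there are exactly two Lagrangians, $U_\fl$ and
another line $R_\fl$. For a ramified twist, inertia acts as $-1$ on the
$4$-torsion. So its rational point of order $2$ has a ramified Kummer class,
and its Kummer image is $R_\fl$. Thus $\Sel^\pm(m)$ is obtained from
$\Sel^\pm(1)$ by replacing $U_\fl$ with $R_\fl$ for $\fl\mid m$.

Two Lagrangians in the same family have a common Lagrangian complement. Indeed,
in a suitable hyperbolic basis $u_i,u_i'$ they are spanned by the $u_i$, and by
$u'_1,\ldots,u'_{2r},u_{2r+1},\ldots$, respectively. Take the span of the
$u_{2i-1}+u'_{2i}$ and $u_{2i}+u'_{2i-1}$ for $i\le r$, together with the $u'_i$
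for $i>2r$.
\medskip

\noindent{\bf Proof of Proposition \ref{cube}.} Let $S'$ consist of the finite
places of $S$ not above $p'$. Let $\cK^+,\cK^-\subset\cH_{S'}$ be the Kummer
images of $A$ and $A^D$. They lie in opposite families, by (\ref{parity}). Let
$c_*\in\cH_{S'}$ have components $c_v$ above $p$ and $0$ elsewhere. Then
$c_*\in\cK^+$. Every local Kummer class comes from a point with $y\neq0$, so
Lemma \ref{obstruction} shows that $c_*\notin\cK^-$. Hence $\cK^+$ and
$(\cK^-\cap c_*^\perp)+\langle c_*\rangle$ lie in the same family. Lifting a
common complement of their images in $c_*^\perp/\langle c_*\rangle$, we get a
Lagrangian $\Lambda_0\subset\cH_{S'}$ with
\begin{equation}\label{Lzero}
\Lambda_0\cap\cK^+=\langle c_*\rangle,\qquad\Lambda_0\cap\cK^-=0.
\end{equation}

Suppose that $b_1,\ldots,b_{j-1}$ have been constructed. Each is minimal, so
each $\nu(b_i)$ is even by (\ref{parity}) and (Q3). Let $\Lambda_i$ be a common
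Lagrangian complement of $\bigoplus_{\fl\mid b_i}U_\fl$ and
$\bigoplus_{\fl\mid b_i}R_\fl$. Let $\Sigma$ consist of $S'$ and the primes of
$b_1\cdots b_{j-1}$, and put
$\Lambda^*=\Lambda_0\oplus\cdots\oplus\Lambda_{j-1}\subset\cH_\Sigma$.

For $b$ prime to $\Sigma$, let $W(b)\subset H^1(F,V)$ consist of the classes
which lie in $R_\fl$ for $\fl\mid b$ and are unramified outside $\Sigma$ and
$b$. Let $\Lambda(b)$ be the image of $W(b)\to\cH_\Sigma$, and $W^0(b)$ its
kernel. We will find $b$ such that
\begin{equation}\label{goal}
W^0(b)=0,\quad\Lambda(b)=\Lambda^*,\quad
W(b)\mbox{ contains a standard class $c$ with image }(c_*,0).
\end{equation}
By (\ref{Lzero}), the product of $b$ with any set of the earlier $b_i$ is then
minimal, so we can take $b_j=b$.

We first construct $c$. Let $\Sigma_0$ be the set of places of $F_0$ below
$\Sigma$, and let $x\in\cH_{\Sigma_0}$ have components $c_v$ above $p$ and $0$
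elsewhere. On the classes over $F_0$ unramified outside $\Sigma_0$, consider
the functional $\lambda=\langle\,\cdot\,,x\rangle$. If $\lambda=0$, then by
(Q2) one of these classes $c$ has image $x$, and we start with $b=1$.
Otherwise, choose a Kolyvagin prime $w\notin\Sigma_0$ of $F_0$ realizing
$\lambda$, by Lemma \ref{cheb}. As $x$ is orthogonal to $\ker\lambda$,
Poitou--Tate duality gives a class $c$ with image $x$ which is unramified
outside $\Sigma_0\cup\{w\}$. By (Q1) we have $q_w(c_w)=0$. Pairing $c$ with a
class on which $\lambda=1$ shows that $c_w\notin U_w$. So $c_w\in R_w$, and we
start with $b=w\OO_F$. In both cases $c\in W(b)$.

We now enlarge $b$. Let $\lambda\ne0$ be a functional on $W(b)$ with
$\lambda(c)=0$, and let $\fl$ be a new Kolyvagin prime of $F$ realizing it.
Then $c\in\ker\lambda\subset W(b\fl)$. Pairing with a class on which
$\lambda=1$ shows that elements of $W^0(b\fl)$ vanish at $\fl$. Hence
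\[
W^0(b\fl)=W^0(b)\cap\ker\lambda.
\]
Since $c\notin W^0(b)$, we reach $W^0(b)=0$ after adding $\dim W^0(b)$ primes.

If now $\Lambda(b)\ne\Lambda^*$, pick $y\in\Lambda^*\smallsetminus\Lambda(b)$
and take $\lambda=\langle\,\cdot\,,y\rangle$. This kills $c$. The Lagrangian
$\Lambda(b\fl)$ contains $\Lambda(b)\cap y^\perp$. It differs from $\Lambda(b)$,
because the dimensions of $\Sel^+(b\fl)$ and $\Sel^+(b)$ have different parity.
Only two Lagrangians contain $\Lambda(b)\cap y^\perp$, so
\[
\Lambda(b\fl)=(\Lambda(b)\cap y^\perp)+\langle y\rangle.
\]
The intersection with $\Lambda^*$ has grown. After at most $\dim\Lambda^*$ such
steps we obtain (\ref{goal}).

The initial $b$ has $\nu(b)\le[F:F_0]$ and $W^0(b)\subset\Sel^+(b)$. Therefore
\[
\nu(b_j)\le 2[F:F_0]+\dim\Sel^+(1)+\dim\cK^++\nu(b_1\cdots b_{j-1}),
\]
which gives a bound $C$ independent of $M$. \Endproof

\section{Derived classes}\label{SectDerived}

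Let $\chi_m$ be the character of $K(\sqrt{s_m})/K$, and put
\[
P(m)=\sum_{\sigma\in\Gal(H(m)/K)}\chi_m(\sigma)\,\sigma x_m\ \in A^{s_m}(K).
\]

\begin{proposition}\label{nonzero}
For a suitable choice of $M$, there is a minimal $m$ for which $P(m)$ has
infinite order.
\end{proposition}

Fix a complex conjugation $\tau$ and put $y_n=(1+\tau)\Tr_{H(n)/K(n)}\,x_n$. The
point $y_1$ is independent of $M$. It has infinite order by (H4), since $A^D(F)$
is finite. From (H1)--(H3) we get
\begin{equation}\label{relations}
\Tr_{K(n\fl)/K(n)}\,y_{n\fl}=a_\fl y_n,\qquad
y_{n\fl}\equiv h_\fl\Fr_\fl(y_n)
\end{equation}
modulo every prime above $\fl$, where $h_\fl=(|\fl|+1)/2^M$ is even. Choose a
generator $\sigma_\fl$ of $\Gal(K(\fl)/K)$. Summing over $0\le i<2^M$, put
\[
\Tr_\fl=\sum\sigma_\fl^i,\qquad\partial_\fl=\sum i\,\sigma_\fl^i,\qquad
X_\fl=\sum(-1)^i\sigma_\fl^i,
\]
and extend this notation multiplicatively. For coprime $m,n$ let
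\[
z_m(n)=\partial_nX_m\,y_{mn}\ \in A^{s_m}(K(n)).
\]
As $(\sigma_\fl-1)\partial_\fl=2^M-\Tr_\fl$, this point is invariant under
$\Gal(K(n)/K)$ modulo $2^M$. There is no $2$-torsion over $K(n)$, so its Kummer
class descends uniquely to a class
\[
\kappa_m(n)\in H^1(K,A^{s_m}[2^M]),
\]
whose order is that of $z_m(n)$ modulo $2^M$. We have
$\tau\partial_\fl\tau^{-1}\equiv-\partial_\fl \pmod{2^M}$, and $\tau$ commutes
with $X_m$. So $\tau$ acts on $\kappa_m(n)$ by a sign
$\epsilon_m(-1)^{\nu(n)}$, with $\epsilon_m$ independent of $n$.

The next lemma is Kolyvagin's (compare \cite{Gross}). We include the proof, as
no power of $2$ may be lost.

\begin{lemma}\label{local}
The class $\kappa_m(n)$ lies in the local Kummer image at all places not
dividing $n$. If $\fl\nmid mn$, then $\kappa_m(n\fl)$ becomes trivial over the
completion of $K(\fl)$ at $\fl$, and the localizations of $\kappa_m(n\fl)$ and
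$\kappa_m(n)$ at $\fl$ have the same order.
\end{lemma}

\Proof The image of $\kappa_m(n)$ in $H^1(K,A^{s_m})$ is split by $K(n)$. The
places above $S$ and $m$ split completely in $K(n)/K$. The other places not
dividing $n$ are unramified and of good reduction. This proves the first claim.

The prime $\fl$ splits completely in $K(mn)/K$, so we may identify $A^{s_m}$
with $A$ over $K_\fl$. Also $A[2^M]\subset A(K_\fl)$. Let $z$ be the reduction
of $z_m(n)$. By (\ref{relations}), $z_m(n\fl)$ reduces to
$2^{M-1}(2^M-1)h_\fl\Fr_\fl(z)$. This is divisible by $2^M$, which proves the
second claim.

Thus $\kappa_m(n\fl)$ is locally a homomorphism on $\langle\sigma_\fl\rangle$.
Its value at $\sigma_\fl$ has the same reduction as
$-(\sigma_\fl-1)z_m(n\fl)/2^M$, namely
\[
\frac{a_\fl-(|\fl|+1)\Fr_\fl}{2^M}\,z.
\]
The class $\kappa_m(n)$ is locally an unramified homomorphism. Its value at
Frobenius reduces to
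\[
(\Fr_\fl^2-1)\frac{z}{2^M}=\frac{a_\fl\Fr_\fl-(|\fl|+1)}{2^M}\,z.
\]
As $\Fr_\fl^2z=z$, these two values are interchanged by $\Fr_\fl$. \Endproof

Fix $m$. Call $n$ {\em maximal} if the order of $\kappa_m(n)$ is as large as
possible, among all $n$ prime to $m$.

\begin{lemma}\label{exchange}
Suppose that some $\kappa_m(n)$ has order at least $4$. Then every $n$ prime to
$m$ divides a maximal one. If $m$ is minimal, then $n=1$ is maximal.
\end{lemma}

\Proof Let $n$ be maximal. According to its sign $\pm$, the class $\kappa_m(n)$
descends uniquely to a class over $F$ with coefficients in $A^{s_m}[2^M]$ or
$A^{Ds_m}[2^M]$. Its multiple of order $2$ comes from a unique non-zero class
$\xi(n)\in H^1(F,V)$. We claim that
\[
\xi(n)\in\Sel^\pm(mn).
\]
Outside $n$, twice the descended class satisfies the Kummer conditions, by
Lemma \ref{local} and corestriction. As the order is at least $4$, so does
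$\xi(n)$. At any Kolyvagin prime $\fl\nmid m$, the maps
\[
H^1(F_\fl,V)\longrightarrow H^1(K_\fl,V)\longrightarrow H^1(K_\fl,A[2^M])
\]
are injective. The first is so because $V$ is free over
$\FF_2[\Gal(K_\fl/F_\fl)]$. The second is so, also over extensions of $K_\fl$,
because the Galois action is trivial. Over the completion of $K(\fl)$, the line
$U_\fl$ survives. The line $R_\fl$ dies there, since the point of order $2$ on
$A^{s_\fl}$ becomes divisible by $2$. So Lemma \ref{local} gives
$\xi(n)_\fl\in R_\fl$ for $\fl\mid n$, and the claim follows.

The same injectivity and Lemma \ref{local} show that, for $\fl\nmid mn$,
\begin{equation}\label{step}
n\mbox{ is maximal and }\xi(n)_\fl\ne0
\iff n\fl\mbox{ is maximal and }\xi(n\fl)_\fl\ne0.
\end{equation}

Now let $n$ be maximal and let $\fl\nmid m$ be any Kolyvagin prime. By (Q2)
there is a class $\eta\neq0$ satisfying the conditions of $\Sel^\mp(mn)$ away
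from $\fl$. Some functional is non-zero on both $\eta$ and $\xi(n)$. So Lemma
\ref{cheb} gives $\fl'\nmid mn\fl$ with $\eta_{\fl'}\ne0$ and
$\xi(n)_{\fl'}\ne0$. By (\ref{step}), $n\fl'$ is maximal and
$\xi(n\fl')_{\fl'}$ generates $R_{\fl'}$. The local pairings of $\eta$ with
$\xi(n\fl')$ vanish away from $\fl$ and $\fl'$, and the one at $\fl'$ is
non-zero. By reciprocity,
\begin{equation}\label{swap}
\xi(n\fl')_\fl\ne0.
\end{equation}
If $\fl\nmid n$, then $n\fl'\fl$ is maximal by (\ref{step}). Iterating this
proves the first assertion.

Let $m$ be minimal, with $\Sel^+(m)=\langle c\rangle$, and take $n$ maximal with
$\nu(n)$ least. By (\ref{step}), $\xi(n)$ vanishes at all primes of $n$. Hence
it lies in $\Sel^\pm(m)$, and so equals $c$. Suppose that $\fl\mid n$, and
choose $\fl'$ as above, so that $c_{\fl'}\ne0$. By (\ref{swap}) and
(\ref{step}), $n\fl'/\fl$ is maximal. It has as many primes as $n$, so
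$\xi(n\fl'/\fl)$ equals $c$ and vanishes at $\fl'$. This contradiction shows
that $n=1$. \Endproof

\noindent{\bf Proof of Proposition \ref{nonzero}.} Choose $t$ such that $y_1$
is not divisible by $2^t$ in $A(K)\otimes\ZZ_2$. Let $C$ be as in Proposition
\ref{cube}, put $M=t+C+1$, and choose $b_1,\ldots,b_t$ accordingly. Then
$\kappa_1(1)$ has order at least $4$. By Lemma \ref{exchange} with $m=1$, there
is a maximal $n$ divisible by $b=b_1\cdots b_t$. The module
$\Pi=A(K(n))\otimes\ZZ_2$ is free over $\ZZ_2$, and maximality gives
$\partial_ny_n\notin2^t\Pi$.

Put $\partial'_\fl=\sum_{i\ \mathrm{odd}}\sigma_\fl^i$. Then
$\partial'_\fl\equiv\partial_\fl \pmod 2$, so
\[
\prod_{i=1}^t(\partial_{b_i}-\partial'_{b_i})\cdot\partial_{n/b}\,y_n
\ \in2^t\Pi.
\]
Expanding the product, we find a non-empty set $I$ such that
$m=\prod_{i\in I}b_i$ satisfies $\partial'_m\partial_{n/m}y_n\notin2^t\Pi$. This
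$m$ is minimal. Since $2\partial'_\fl=\Tr_\fl-X_\fl$, the relations
(\ref{relations}) give
\[
2^{\nu(m)}\,\partial'_m\partial_{n/m}\,y_n\equiv\pm z_m(n/m)\pmod{2^M\Pi}.
\]
As $t+\nu(m)\le M-1$, we get $z_m(n/m)\notin2^{M-1}\Pi$. So $\kappa_m(n/m)$ has
order at least $4$, and Lemma \ref{exchange} gives $\kappa_m(1)\ne0$. Hence
$X_my_m$, which is $(1+\tau)P(m)$ as a point of $A$, has infinite order.
\Endproof

\section{Many twists}\label{SectTwists}

Fix $m$ as in Proposition \ref{nonzero}, and a standard
$\gamma\in F_0[\theta]$ representing the generator of $\Sel^+(m)$. Let $S_1$
consist of $S$ and the primes of $m$. Let $\cP$ be the set of primes outside
$S_1$ which are inert in $K$ and whose Frobenius has order $3$ on $V$. Let
$\cS$ be the group of $s\in F^\times$ which are squares at the finite places of
$S_1$ and have even valuation at all primes outside $\cP$.

\begin{proposition}\label{many}
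$T_4(\gamma)$ contains a subgroup $\cS'\supset F^{\times2}$ of finite index in
$\cS$.
\end{proposition}

\Proof Put $A_1=A^{s_m}$. At the primes of $\cP$ the local cohomology of $V$
vanishes. So for $s\in\cS$ the $2$-Selmer groups of $A_1^s$ and $A_1^{Ds}$ are
$\Sel^+(m)$ and $0$. Let $Z\subset\cS/F^{\times2}$ be the set of $s$ for which
$A_1^s(K)$ is infinite. For $s\in Z$ the group $A_1^s(F)$ is infinite, so
$\gamma$ is the Kummer class of one of its points. That is,
\begin{equation}\label{inT}
d_0s_ms\in T(\gamma)\qquad(s\in Z).
\end{equation}

Choose $e$ such that $P(m)$ is not divisible by $2^{e+1}$ in
$A_1(K)\otimes\ZZ_2$. We claim that $Z$ has density at least $2^{-e}$ in every
finite subgroup $W\subset\cS/F^{\times2}$. Let $n$ be the product of the primes
at which some element of $W$ has odd valuation. By (H1), $K_W=K(\sqrt W)$ lies
in $H(mn)$. Put
\[
z=\sum_{\sigma\in\Gal(H(mn)/K_W)}\chi_m(\sigma)\,\sigma x_{mn}\ \in A_1(K_W).
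\]
As $a_\fl$ is odd for $\fl\in\cP$, (H2) shows that $\Tr_{K_W/K}\,z$ is an odd
multiple of $P(m)$. The submodule $A_1(K)\otimes\ZZ_2$ of the free module
$A_1(K_W)\otimes\ZZ_2$ is saturated, being a module of invariants. So there is a
linear form $\lambda:A_1(K_W)\to\ZZ/2^{e+1}$ with $\lambda(P(m))\ne0$. Let
$\chi^s$ be the character of $K(\sqrt s)/K$, and put
\[
\Phi(s)=\sum_{\sigma\in\Gal(K_W/K)}\chi^s(\sigma)\,\lambda(\sigma z)
\qquad(s\in W).
\]
Then $\Phi(1)\neq0$, and $\Phi(s)\ne0$ implies $s\in Z$.

Use a basis of $W$ to describe $s$ by coordinates $w_i\in\{0,1\}$. Each
$\chi^s(\sigma)$ is a product of distinct factors $1-2w_i$. Hence $\Phi$ is a
non-zero multilinear polynomial over $\ZZ/2^{e+1}$ of degree at most $e$. Take
a monomial of largest degree occurring in $\Phi$. However we fix the variables
not in this monomial, the resulting polynomial is non-zero, and so takes a
non-zero value. This proves the claim.

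Bogolyubov's lemma \cite[Chapter 4]{TV} says that the fourfold sumset of a set
of density $\delta$ in a finite $\FF_2$-space contains a subspace of codimension
at most $\delta^{-2}$. So for each $W$ there is a homomorphism
$W\to\FF_2^{4^e}$ whose kernel consists of products of four elements of $Z$. By
compactness there is such a homomorphism on all of $\cS/F^{\times2}$. Now apply
(\ref{inT}). \Endproof

\section{An open set}\label{SectOpen}

For any $\gamma\in L[\theta]$ put
\[
B(\gamma)=\{2p\pi t\mid t\in L,\ 1-\pi t^2\in T_4(\gamma)\}.
\]
Let $Q(\gamma)$ be the set of elements $(1+u)/(1+u')-1$, where $u$ and $u'$ are
each a sum of eight elements of $B(\gamma)$, and $u'\ne-1$. By a
{\em neighbourhood in $F$} we mean a set
$\{z\in F\mid |z|_w<\varepsilon\mbox{ for all }w\in\Sigma\}$, where
$\varepsilon>0$ and $\Sigma$ is a finite set of places containing the
archimedean ones.

\begin{proposition}\label{open}
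If $\gamma$ is admissible, then the elements of $Q(\gamma)$ are integral at all
$v\mid p$. For the standard element $\gamma$ of \S\ref{SectTwists}, the set
$Q(\gamma)$ contains a neighbourhood in $F$.
\end{proposition}

The first assertion follows from Lemma \ref{obstruction}. Indeed, if
$v(\pi t^2)<-v(4)$, then $1-\pi t^2$ is $-\pi$ times a square in $L_v$. This is
not a square, as $\sqrt{-1}\in L$. So $v(4\pi t^2)\ge0$ whenever
$1-\pi t^2\in T_4(\gamma)$, and $v>0$ on $B(\gamma)$.

The second assertion needs two lemmas. Put $\OO=\OO_F$ and $r=[F:\QQ]$, and let
$\|\cdot\|$ be the sup-norm on $F\otimes\RR$ for a $\ZZ$-basis of $\OO$. The
first lemma is a form of Schnirelmann's argument on sums of two primes.

\begin{lemma}\label{sieve}
There is $\delta>0$ such that, for infinitely many positive integers $X$, there
are a non-zero $y\in\OO$ and a set $\cE\subset\OO$ with
\[
\|y\|\le X,\qquad\|x\|\le X\ \ (x\in\cE),\qquad|\cE|\ge\delta X^r,\qquad
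y^{-1}\cE\subset B(\gamma)+B(\gamma).
\]
\end{lemma}

\Proof Let $F'=F(\sqrt\pi)$. By the choice of $D$, some element of $G_{F'}$ is
non-trivial on $K$ and has order $3$ on $V$. So the primes $\fQ$ of $F'$ of
degree one lying above $\cP$ have positive density. Choose a modulus
$\mathfrak f$ such that elements congruent to $1$ modulo $\mathfrak f$ have
relative norms which are squares at the finite places of $S_1$. Restrict to a
set of $\fQ$ of positive upper density in a single ray class, and fix one of
them, $\fQ_0$. By the unit theorem, $\fQ\fQ_0^{-1}$ has a generator congruent to
$1$ modulo $\mathfrak f$ whose conjugates are $O(|\fQ|^{1/2r})$. Its relative
norm lies in $\cS$. For a set of $\fQ$ of positive upper density, these norms
lie in one coset of $\cS'$. Multiply the corresponding generators by a fixed one
among them, and by a fixed integer to clear denominators.

For infinitely many $X$ we thus obtain $\gg X^{2r}/\log X$ elements
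$y+z\sqrt\pi$, with $y,z\in\OO$ of size $O(X)$ and $y^2-\pi z^2\in\cS'$. Each
generates a fixed ideal times a prime of norm greater than $X$. By Lemma
\ref{obstruction} we have $y\ne0$. Let $Z_y$ be the set of $z$ occurring with a
given $y$. Then $2p\pi y^{-1}Z_y\subset B(\gamma)$, and H\"older's inequality
gives
\begin{equation}\label{lower}
\sum_y|Z_y|^4\gg X^{5r}/(\log X)^4.
\end{equation}

Let $N_y$ be the number of solutions of $z_1+z_2=z_3+z_4$ in $Z_y$. We bound
$\sum_yN_y$ by sifting $(y,z_1,z_2,z_3)\in\OO^4\cong\ZZ^{4r}$. Let
$\ell\le X^{1/2}$ be a rational prime outside a fixed finite set, and let
$\omega(\ell)$ be the number of primes of $F'$ of norm $\ell$. None of these
primes divides any of the four elements $y+z_i\sqrt\pi$. This excludes
$4\omega(\ell)$ distinct hyperplanes of $\FF_\ell^{4r}$, that is, a proportion
$4\omega(\ell)/\ell+O(\ell^{-2})$ of the residue classes. Since $\omega(\ell)$
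has mean value $1$, this is a sieve of dimension $4$. The large sieve
\cite[\S12.1]{Serre} gives
\[
\sum_yN_y\ll X^{4r}/(\log X)^4.
\]
By Cauchy--Schwarz, $|Z_y|^4\le|Z_y+Z_y|\,N_y$. Comparing with (\ref{lower}), we
find $y$ with $|Z_y+Z_y|\gg X^r$. Take $\cE=2p\pi(Z_y+Z_y)$, and replace $X$ by
a constant multiple. \Endproof

\begin{lemma}\label{ratio}
There are a positive integer $k$ and $\varepsilon>0$ with the following
property. All but finitely many $b\in F^\times$ with $b\equiv1$
$(\mathrm{mod}^\times k)$ and $|b-1|_w<\varepsilon$ for all $w\mid\infty$ can be
written as
\[
b=\frac{y+u}{y+u'},\qquad u,u'\in\cE+\cE-\cE-\cE,
\]
for one of the pairs $(y,\cE)$ of Lemma \ref{sieve}.
\end{lemma}

\Proof Let $\psi$ be the character of $F\otimes\RR$ obtained by composing the
trace with $\RR\to\RR/\ZZ\cong S^1$, and let $\OO^\vee$ be the inverse
different. Put $Y=20X$. For $\omega\in Y^{-1}\OO^\vee/\OO^\vee$ and $x\in\OO$,
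let
\[
a_\omega=\Big|Y^{-r}\sum_{z\in\cE}\psi(\omega z)\Big|^4,\qquad
f(x)=\sum_\omega a_\omega\psi(\omega x).
\]
Then $Y^{3r}f(x)$ counts the solutions in $\cE$ of
$z_1+z_2-z_3-z_4\equiv x \pmod Y$. So
\begin{equation}\label{support}
f(x)\ne0,\ \|x\|\le11X\quad\Longrightarrow\quad x\in\cE+\cE-\cE-\cE.
\end{equation}
We have $a_0\ge\delta_1:=(\delta/20^r)^4$, and $\sum a_\omega^{1/2}\le1$ by
Parseval's identity. Put $\eta=\delta_1^2/10$. At most $1/\eta$ frequencies have
$a_\omega\ge\eta^2$, and the sum of the other coefficients is at most $\eta$.
Along a subsequence of the $X$, we may label the former frequencies
$\omega_1=0,\omega_2,\ldots,\omega_h$, with $h$ constant.

We regard each $\omega_i$ as a sequence, indexed by $X$, in the torus
$(F\otimes\RR)/\OO^\vee$. Call such a sequence {\em small} if its distance from
$0$ is $O(1/X)$. Small sequences form an $\OO$-module. By a diagonal argument we
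may assume, for each $\OO$-linear combination of the $\omega_i$, that either it
is small or $X$ times its distance from $0$ tends to infinity. Call $\omega_i$
{\em rational} if some non-zero $\OO$-multiple of it is small. Choose $k$ such
that $k\omega_i$ is small for all rational $\omega_i$. For these we write
$\omega_i=\omega_i'+\omega_i''$, with $k\omega_i'=0$ and
$\|\omega_i''\|=O(1/X)$. Let $f_0$ be the sum of the corresponding terms of $f$.

Write $b=\alpha/\beta$, with $\alpha,\beta\in\OO$ and
$\alpha\equiv\beta\equiv1\pmod k$. Let $\mathbb E$ denote the mean over all
$\mu\in\OO$ with $\|\beta\mu-y\|\le10X$. We keep $b$ fixed and let
$X\to\infty$. If $\omega$ is a combination of the $\omega_i$ which is not small,
then $\mathbb E\,\psi(\omega\mu)\to0$, by summing geometric series. If
$\alpha\omega_i-\beta\omega_j$ is small for two different ratios $\alpha/\beta$,
then $\omega_i$ and $\omega_j$ are both rational. So, for all but at most $h^2$
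values of $b$,
\begin{equation}\label{mean}
\Big|\mathbb E\,f(\alpha\mu-y)f(\beta\mu-y)-
\mathbb E\,f_0(\alpha\mu-y)\overline{f_0(\beta\mu-y)}\Big|\le2\eta+o(1).
\end{equation}

For rational $\omega_i$ we have
$\psi(\omega_i(\alpha-\beta)\mu)=\psi(\omega_i''(b-1)\beta\mu)$. As
$\|\beta\mu\|\le11X$, it follows that
\[
|f_0(\alpha\mu-y)-f_0(\beta\mu-y)|\le C'\varepsilon,
\]
with $C'$ independent of $b$ and $X$. Next, $\mathbb E\,f_0(\beta\mu-y)=a_0+o(1)$.
Indeed, if $\omega_i'\ne0$, then $\beta\omega_i=\omega_i'+\beta\omega_i''$ stays
away from $0$. If $\omega_i'=0$ and $i\ne1$, then $Y\omega_i''$ is a bounded
non-zero element of $\OO^\vee$, while the points $(\beta\mu-y)/Y$ become
equidistributed in a fundamental cube for $\OO$. In both cases the term has
mean $o(1)$.

Hence $\mathbb E\,|f_0(\beta\mu-y)|^2\ge\delta_1^2-o(1)$, and (\ref{mean}) gives
\[
\mathbb E\,f(\alpha\mu-y)f(\beta\mu-y)\ge\delta_1^2-2\eta-C'\varepsilon-o(1).
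\]
Choose $\varepsilon$ so small that $C'\varepsilon\le\eta$, and that
$\|\alpha\mu-y\|\le11X$ throughout the range of $\mu$. For large $X$ there is
then some $\mu\ne0$ with $f(\alpha\mu-y)f(\beta\mu-y)\ne0$. By (\ref{support}),
we may take $u=\alpha\mu-y$ and $u'=\beta\mu-y$. \Endproof

\noindent{\bf End of the proof of Proposition \ref{open}.} As
$B(\gamma)=-B(\gamma)$, the elements $u/y$ and $u'/y$ of Lemma \ref{ratio} are
sums of eight elements of $B(\gamma)$. So $b-1\in Q(\gamma)$. Thus $Q(\gamma)$
contains all but finitely many elements of a neighbourhood. It also contains
$0$, so it contains a smaller neighbourhood. \Endproof

\section{Integrality at a prime}\label{SectPrime}

We now let $F$ vary. Let $\OO_p$ be the ring of elements of $L$ integral at all
$v\mid p$, and put
\[
J_p=\{x\in L\mid v(\varpi x^6)>0\mbox{ for all }v\mid p\}.
\]
This is an $\OO_p$-module containing $\OO_p$.

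\begin{theorem}\label{ball}
There is a single existential formula which, for every prime $p$ and suitable
values of its parameters, defines $J_p$ in $L$.
\end{theorem}

\Proof The element $\gamma$ of Proposition \ref{open} depends on $F$, but it
always lies in $F_0[\theta]$. We will use the case $F=F_0$ to define a set of
admissible elements that is large enough for every $F$.

Proposition \ref{open} for $F=F_0$ gives a standard $\gamma_0$ such that
$Q(\gamma_0)$ contains a neighbourhood in $F_0$. Let $\Sigma_0$ be its set of
places. By weak approximation we can change $\varpi\in F_0^\times$, keeping its
valuations above $p$, so that $-\varpi$ is a sixth power at the places of
$\Sigma_0$ not above $p$. This does not change $J_p$. We use the following
variant of Kochen's operator:
\[
\varphi(s)=\frac{s}{1+\varpi s^6}.
\]
For $v\mid p$ we have $v(\varpi s^6)\ne0$, and it follows that
$\varphi(L)\subset J_p$. Conversely, let $x\in J_p$ lie in a number field
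containing $F_0$. By Hensel's lemma, $u=1+\varpi x^6u^6$ is soluble in each
completion of this field above $p$, and then $\varphi(xu)=x$. So $x$ can be
approximated at all places above $p$ by values of $\varphi$ on that field.

For admissible $\gamma$, put
\[
J(\gamma)=\{\varphi(s)+(\varphi(s')+z')z\mid
s,s'\in L,\ z'\in Q(\gamma_0),\ z\in Q(\gamma)\}.
\]
Then $J(\gamma)\subset J_p$ by Proposition \ref{open}. We claim that
\begin{equation}\label{complete}
J_p\cap F\subset J(\gamma)\quad
\mbox{if $Q(\gamma)$ contains a neighbourhood in $F$}.
\end{equation}
Let $\Sigma$ be the set of places of this neighbourhood, and let
$x\in J_p\cap F$. We can choose $s'\in F_0$ and $z'\in Q(\gamma_0)\cap F_0$ so
that $u=\varphi(s')+z'$ is as large as we please at the places of $\Sigma$ not
above $p$. Indeed, above $\Sigma_0$ we take $s'$ near a pole of $\varphi$ and
$z'$ small. At the other places we take $s'$ small and $z'$ large. Having fixed
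$u\ne0$, choose $s\in F$ with $\varphi(s)$ very close to $x$ above $p$, and small
at the other places of $\Sigma$. Then $z=(x-\varphi(s))/u$ lies in the
neighbourhood. This proves (\ref{complete}).

In particular $J_p\cap F_0\subset J(\gamma_0)\subset J_p$. For large $k$, every
element of
\[
\Gamma=\gamma_0+p^k\big(J(\gamma_0)+J(\gamma_0)\theta+J(\gamma_0)\theta^2\big)
\]
has the same square class as $\gamma_0$ at all places above $p$, and so is
admissible. Also $\Gamma$ contains all elements of $F_0[\theta]$ which are close
enough to $\gamma_0$ above $p$. Any standard $\gamma$ can therefore be moved into
$\Gamma$ by multiplying it by a square, which does not change $T(\gamma)$. By
Proposition \ref{open} and (\ref{complete}), the set
$J'=\bigcup_{\gamma\in\Gamma}J(\gamma)$ satisfies
\[
J_p\cap L^+\subset J'\subset J_p.
\]

Finally, let $\beta_1,\ldots,\beta_h\in\OO_L$ be a basis of $L/L^+$. Given
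$x\in J_p$, approximate it by some $\varphi(s)$ so closely that the coordinates
of $x-\varphi(s)$ lie in $\OO_p$. We obtain
\[
J_p=\varphi(L)+\beta_1J'+\cdots+\beta_hJ'.
\]
Writing elements of $L[\theta]$ as triples, we see that the right-hand side is
given by an existential formula. Its parameters are $p,p^k,\pi,\varpi$, the
$\beta_j$, and the coefficients of $g$ and $\gamma_0$. The formula itself does
not depend on $p$. \Endproof

\section{Proof of Theorem \ref{main}}\label{SectProof}

We have $\OO_p=\{x\in L\mid xJ_p\subset J_p\}$, since all powers of such an $x$
lie in $J_p$. By Theorem \ref{ball}, the rings $\OO_p$ therefore all belong to
one definable family of subsets of $L$. Following J.~Robinson, we remove the
parameters by taking an intersection. Call a member $R$ of the family
{\em good} if it is a subring and every element of $L$ is a quotient of two
elements of $R$ which generate the unit ideal. This is a first-order condition on
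the parameters. A good ring is integrally closed in $L$, so it contains $\OO_L$.
Each $\OO_p$ is good, being a union of semilocal Dedekind domains. Hence
$\OO_L$ is the intersection of the good members, and is definable without
parameters.

It remains to define $\ZZ$. We use the set
\[
\cR=\{x\in\OO_L\mid\forall u\in\OO_L^\times\ \exists u'\in\OO_L^\times:\
u'-1\equiv x(u-1)\ \ (\mathrm{mod}\ (u-1)^2)\}
\]
introduced in \cite{MRS}. Taking $u'=u^x$ shows that $\ZZ\subset\cR$. For CM
fields the next lemma is proved in \cite{MRS}.

\begin{lemma}\label{real}
Every element of $\cR$ is totally real.
\end{lemma}

\Proof Let $L_0=L^+(i)$. A unit $u\equiv1\pmod3$ of $L_0$ lies in $L^+$, since
$u/\bar u$ is a root of unity congruent to $1$ modulo $3$. Let $x\in\cR$, let
$\varepsilon\equiv1\pmod 3$ be a unit of $L$, and take $u=\varepsilon^{3^k}$.
The corresponding $u'$ satisfies
\[
N_{L/L_0}(u')\equiv1+\Tr_{L/L_0}(x(u-1))\pmod{3^{2k}},
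\]
and the left-hand side lies in $L^+$. Fix an embedding
$L^+\to\bar\QQ\subset\bar\QQ_3$. Let $\sigma$ run through its extensions to $L$,
and put $\eta_\sigma=\sigma(i)/i=\pm1$. Subtract the conjugate congruence, divide
by $3^k$ and let $k\to\infty$. We obtain
\[
\sum_\sigma\eta_\sigma\,\sigma(x)\log_3\sigma(\varepsilon)=0.
\]
By Brumer's $p$-adic version of Baker's theorem \cite{Brumer}, the
$\bar\QQ$-linear relations among these logarithms are spanned by the rational
ones. An intersection of subspaces defined over $\QQ$ is defined over $\QQ$. So
$(\eta_\sigma\sigma(x))_\sigma$ is a $\bar\QQ$-linear combination of integer
vectors $(n_\sigma)$ such that $\prod_\sigma\sigma(\varepsilon)^{n_\sigma}$ is a
root of unity for {\em all} units $\varepsilon$ of $L$.

Let $(n_\sigma)$ be such a vector, and let $c\in\Gal(\bar\QQ/\QQ)$ be any complex
conjugation. It permutes the $\sigma$. Choose a number field in $L$ which
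contains $\zeta_8$ and on which the $\sigma$ are distinct, and put $n_\sigma=0$
for its other embeddings. By Dirichlet's unit theorem, $n_\sigma+n_{c\sigma}$ is
the same for all its embeddings. Those which give $\sqrt2$ the other sign show
that this value is $0$. Thus $n_{c\sigma}=-n_\sigma$. As
$\eta_{c\sigma}=-\eta_\sigma$, we get $c\sigma(x)=\sigma(x)$. So $\sigma(x)$ is
fixed by every complex conjugation. \Endproof

We finish with a bounding argument of the kind used by J.~Robinson \cite{Rob62}
and J.~Denef \cite{Denef}. For $k,h,a\in\cR$, let $Y(k,h,a)$ be the set of
$x\in\cR$ such that $x$ and $k-x$ are sums of four squares of elements of $\cR$,
and $h+x$ divides $a$ in $\OO_L$. By Lemma \ref{real}, we have $0\le x\le k$ in
every real embedding of $\QQ(x,k)$. In particular, no such set contains
$\NN=\{0,1,2,\ldots\}$.

Now let $k\in\NN$, let $h>k^{k+1}$ be an integer, and put
$a=\prod_{j=0}^k(h+j)$. Then $Y(k,h,a)$ contains $0,1,\ldots,k$. Conversely, if
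$x\in Y(k,h,a)$, then
\[
\frac{1}{h+x}\prod_{j=0}^k(j-x)
\]
is an algebraic integer all of whose conjugates have absolute value less than
$1$. So it vanishes, and $Y(k,h,a)=\{0,1,\ldots,k\}$.

Consequently, an element $n\in L$ lies in $\NN$ if and only if some set
$Y=Y(k,h,a)$ contains $0$ and contains $x+1$ for every $x\in Y$ other than $n$.
This defines $\NN$, and hence $\ZZ$, without parameters. As the theory of $\ZZ$
is undecidable, so is that of $L$. \Endproof

\end{document}
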